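\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemm}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem*{coro}{Corollary}

\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}

\title[Distribution of resonances and antibound states]
{Distribution of resonances and antibound states\\
in the semiclassical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limiting distribution, in the whole complex plane, of the
resonances of $-h^2\Delta+V$ as $h\to0$. In odd dimensions $n\geq3$,
the potential is any bounded real function supported in a ball and
having a strict sign near its boundary, and $h$ avoids a set of density
zero. The limit is the sum of a Weyl measure on the two coordinate axes
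and of a measure independent of $V$. In dimension one only the Weyl
measure is present, and we need neither the sign condition nor the
exceptional set. As a consequence, bound and antibound states obey the
same Weyl law.
\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be odd and let $V$ be a bounded, real-valued, compactly
supported function on $\mathbb R^n$. We are interested in the operator
$$
P(h)=-h^2\Delta+V(x)
$$
for small $h>0$. As a map $L^2_{\textrm{comp}}\to L^2_{\textrm{loc}}$,
the resolvent $(P(h)-\lambda^2)^{-1}$ continues meromorphically from
$\mathbb C_+=\{\Imag\lambda>0\}$ to $\mathbb C$. Its poles are the
\textbf{resonances}; we count them with their multiplicities
$m(\lambda)$, as in \cite{DZ}.

\begin{defi}
Let $k>0$. We call $k$ a \textbf{bound state} when $ik$ is a resonance,
and an \textbf{antibound state} when $-ik$ is a resonance. The
\textbf{counting measure} of $P(h)$ is
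$$
\mu_h=h^n\sum_{\lambda\neq0}m(\lambda)\delta_\lambda.
$$
\end{defi}

Bindel and Zworski \cite{BZ}, and then Dyatlov and Ghosh \cite{DG},
showed that on a half-line the bound and the antibound states are
exponentially close to each other. The hypothesis of \cite{DG} is a
bump condition: $V$ is positive near the end of its support. Their
theorem locates some of the resonances lying at a fixed distance below
the real axis. Our aim is to locate all of them, in every odd
dimension, by finding the limit of $\mu_h$. Convergence of measures
will always be tested on continuous compactly supported functions.

The answer involves two measures. Let $K$ be the convex hull of the
support of $V$. The \textbf{Weyl measure} $\mathcal W_V$ is given by
$$
\int\varphi\,d\mathcal W_V=\frac1{(2\pi)^n}\sum_\pm
\int_{K\times\mathbb R^n}\varphi\Big(\pm\sqrt{|\xi|^2+V(x)}\Big)\,dx\,d\xi.
$$
It lives on $\mathbb R\cup i\mathbb R$, has no atoms, and is invariant
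under $\lambda\mapsto-\lambda$. Next, for $\lambda\in\mathbb C_+$ and
$\nu\geq0$ put, using principal branches,
\begin{equation}\label{e:psi}
\psi(\lambda,\nu)=2\sqrt{\nu^2-\lambda^2}
-2\nu\log\frac{\nu+\sqrt{\nu^2-\lambda^2}}{-i\lambda},
\qquad p=\Real\psi.
\end{equation}
The set $\Gamma=\{z\in\mathbb C_+\mid p(z,1)=0\}$ is an arc from $-1$
to $1$. For $n\geq3$, put $d\varkappa(\nu)=2\nu^{n-2}\,d\nu/(n-2)!$ and
define the \textbf{sphere measure} $\mathcal S$ by
$$
\int\varphi\,d\mathcal S=\frac1\pi\int_0^\infty\!\!\int_\Gamma
\varphi(-\nu z)\,\frac{|1-z^2|^{1/2}}{|z|}\,|dz|\;\nu\,d\varkappa(\nu).
$$
It is absolutely continuous and lives in the lower half-plane. The same
measure describes the scattering poles of the unit sphere, see
\cite{St}.

\begin{theo}\label{l:main}
Let $n\geq3$ be odd. Suppose that $V$ is bounded, real-valued,
supported in the closed unit ball, and satisfies the \textbf{bump
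condition}
\begin{equation}\label{e:bump}
\exists A>0:\ V(x)>0\text{ for almost every $x$ with }1-A<|x|<1,
\end{equation}
or that $-V$ has these properties. Then there is a set
$\mathcal E\subset(0,1)$, with $|\mathcal E\cap(0,t)|=o(t)$ as $t\to0$,
such that
$$
\mu_h\to\mathcal W_V+\mathcal S\quad\text{as }h\to0,\ h\notin\mathcal E.
$$
\end{theo}

No symmetry or regularity is assumed. The potential is arbitrary inside
the ball $|x|\leq1-A$, and it may vanish at any rate at $|x|=1$; in
particular it may be smooth. The theorem says that, to leading order,
the resonances feel $V$ only on the two axes. Everywhere else they are
distributed like the poles of a hard sphere.

In dimension one we obtain the result for every potential and without
exceptional values of $h$:

\begin{theo}\label{l:line}
Let $n=1$ and let $V\not\equiv0$ be bounded, real-valued, and compactly
supported. Then $\mu_h\to\mathcal W_V$ as $h\to0$.
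\end{theo}

The numerical experiments in \cite{DG} indicate that exponential
closeness can fail without the bump condition. By Theorem~\ref{l:line},
the symmetry of the densities never fails.

A limit of measures cannot tell resonances on the imaginary axis from
resonances near it. On a half-line, Simon \cite{Si} proved that any two
bound states are separated by an antibound state; see also
\cite[Theorem~2]{DG}. We prove a substitute valid in all odd
dimensions, with no sign condition:

\begin{theo}\label{l:simon}
Let $n\geq1$ be odd, let $V$ be bounded, real-valued, and supported in
the unit ball, and fix $0<a<b$. There is a constant $C$ such that for
small $h$ and $a\leq k_1<k_2\leq b$ the following holds. If
$[k_1+e^{-1/h},k_2-e^{-1/h}]$ contains $q$ bound states, then
$[k_1,k_2]$ contains at least $q-Ch^{1-n}$ antibound states.
\end{theo}

\begin{coro}
Fix $0<a<b$. In the setting of Theorem~\ref{l:main} (with
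$h\notin\mathcal E$) or of Theorem~\ref{l:line}, the number of bound
states in $[a,b]$ and the number of antibound states in $[a,b]$ are
both equal to
$$
(2\pi h)^{-n}\Big(\vol\{(x,\xi)\mid -b^2\leq|\xi|^2+V(x)\leq-a^2\}+o(1)\Big).
$$
\end{coro}

For fixed $h$, the asymptotic number of resonances in large discs was
found in dimension one by Regge \cite{R}, Zworski \cite{Z1}, and Froese
\cite{F}, and for radial potentials with a jump at the boundary by
Zworski \cite{Z2}. Stefanov \cite{St} identified the sharp constant in
the upper bound for potentials supported in a ball. This constant is
attained by generic potentials; see Christiansen \cite{C2}, Dinh and Vu
\cite{DV}, and Cunningham \cite{Cu}.

In the semiclassical limit, lower bounds of order $h^{-n}$ go back to
Sj\"ostrand \cite{Sj1}, and a Weyl law for the resonances trapped
behind a barrier is proved in \cite{NSZ}. The work closest to ours is
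Sj\"ostrand's memoir \cite{Sj2}. It gives a Weyl law in a thin
neighborhood of the real axis, with high probability, after a small
random perturbation is added to a potential on a strictly convex
domain. In Theorem~\ref{l:main} the potential is fixed and all of
$\mathbb C$ is covered. On the other hand, we treat only balls and we
obtain no remainder estimate. We do not know whether $\mathcal E$ can
be removed, or whether $\mu_h$ has a limit for other shapes of the
support.

Here is the plan of the proof of Theorem~\ref{l:main}. Everything
reduces to the size of the scattering determinant in $\mathbb C_+$
(Lemma~\ref{l:reduce}). We multiply $V$ by a complex coupling constant
$w$ and bound the determinant from above (Lemma~\ref{l:upper}), as in
\cite{St}. When $\lambda$ and $w$ are both imaginary and $w$ is
exponentially small, the bump condition gives a matching lower bound
(Lemma~\ref{l:lower}). This step rests on the positivity discovered by
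Lax and Phillips \cite{LP}, which was also used in \cite{V,C1,C3}. The
main difficulty is to leave the imaginary axis: the upper bound is
strictly subharmonic in $\lambda$, so the maximum principle does not
apply. The key observation is that the bound becomes harmonic along the
complex curves $w=ie^{-\psi(\lambda,\nu)/h}$. Equality therefore
spreads along these curves, and then to most real values of $w$
(Lemma~\ref{l:spread}). The use of subharmonicity in a coupling
constant is due to Christiansen \cite{C1}. In our problem a real
coupling constant can be absorbed into $h$, which is why the potential
need not be perturbed.

Section~2 collects the auxiliary facts, and the three theorems are
proved in Section~3.

\section{Preliminaries}

We write $B$ for the unit ball and $t_+=\max(t,0)$. Recall
\cite[Theorem~4.1.9]{H} that a sequence of subharmonic functions on a
connected open set, locally uniformly bounded above, either tends to
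$-\infty$ locally uniformly or has a subsequence converging in
$L^1_{\textrm{loc}}$ to a subharmonic function. We refer to this as
\textbf{compactness}.

\begin{lemm}\label{l:harnack}
Let $U\subset\mathbb C$ be open and connected and let $Z\subset U$ be
compact. Let $\omega$ be the area measure on a compact subset of $U$,
or the length measure on a compact segment in $U$. There is a constant
$C$ such that each subharmonic $u\leq0$ on $U$ satisfies
$$
\int|u|\,d\omega\leq C\inf_Z|u|.
$$
\end{lemm}
\begin{proof}
By the maximum principle and homogeneity we may assume $\sup_Zu=-1$. By
compactness, such functions are bounded in $L^1_{\textrm{loc}}$. In the
local Riesz decomposition, their harmonic parts and the masses of their
Riesz measures are therefore bounded. Since
$\int|\log|z-z'||\,d\omega(z)$ is locally bounded in $z'$, the lemma
follows.
\end{proof}

In the next three lemmas, $n\geq3$. For $\tau\geq0$ and
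$\lambda\in\mathbb C_+$, put
$$
v_\tau(\lambda)=\int_0^\infty(p(\lambda,\nu)-\tau)_+\,d\varkappa(\nu).
$$
Define $G(\lambda)=v_0(-\lambda)$ for $\Imag\lambda<0$, and
$G(\lambda)=0$ otherwise. Let $\mathcal W_0$ be the measure obtained
from the definition of $\mathcal W_V$ by taking $V=0$ and
$K=\overline B$.

\begin{lemm}\label{l:phase}
1. The function $p$ is homogeneous of degree 1 and harmonic in
$\lambda$. As $\nu$ grows, it decreases strictly from $2\Imag\lambda$
to $-\infty$. Hence $v_0$ is homogeneous of degree $n$, and
$0\leq v_0-v_\tau\leq C\tau$ locally in $\lambda$.

2. For $\nu>0$, the set
$\Omega_\nu=\{\lambda\in\mathbb C_+\mid p(\lambda,\nu)>0\}$ is
connected and meets the imaginary axis, on which $\psi$ is real.

3. We have $\Delta G=2\pi(\mathcal W_0+\mathcal S)$.
\end{lemm}
\begin{proof}
Put $r=\sqrt{\nu^2-\lambda^2}$, so that $\Real r>0$. Then
$$
\partial_\lambda\psi=\frac{2r}\lambda,\qquad
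\partial_\nu p=-2\log\frac{|\nu+r|}{|\lambda|}.
$$
As $(\nu+r)(\nu-r)=\lambda^2$, we have $|\nu+r|>|\lambda|$ for $\nu>0$.
This gives part~1. The first formula shows that $t\mapsto
p(t\lambda,\nu)$ increases from $-\infty$ to $+\infty$ on $(0,\infty)$,
which gives part~2.

The boundary of $\Omega_\nu$ consists of $\nu\Gamma$ and the real rays
$|\lambda|\geq\nu$, and $p(\cdot,\nu)$ vanishes on it. Extend
$p(\cdot,\nu)_+$ by zero to $\mathbb C$. Its Laplacian is
$|\partial_\lambda\psi|$ times the length measure on
$\partial\Omega_\nu$. We reflect $\lambda\mapsto-\lambda$ and integrate
in $\nu$. The arcs contribute $2\pi\mathcal S$. The rays contribute the
measure on $\mathbb R$ with density
$$
\int_0^{|\lambda|}2\sqrt{1-\nu^2/\lambda^2}\,d\varkappa(\nu)
=(2\pi)^{1-n}n\vol(B)^2|\lambda|^{n-1},
$$
which is $2\pi\mathcal W_0$. Here we used
$2/(n-2)!=(2\pi)^{1-n}|\mathbb S^{n-1}||\mathbb S^{n-2}|$.
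\end{proof}

For a large parameter $N$, define
$E=E_N(\lambda):L^2(\mathbb S^{n-1})\to L^2(B)$ by
$$
Eg(x)=\int_{\mathbb S^{n-1}}e^{-iN\lambda x\cdot\theta}g(\theta)\,d\theta.
$$
Let $H_\ell$ be the space of spherical harmonics of degree $\ell$; its
dimension is $2\ell^{n-2}/(n-2)!+O(\ell^{n-3})$. For $g\in H_\ell$ we
have
\begin{equation}\label{e:bessel}
Eg(\rho\theta)=(2\pi)^{n/2}(-i)^\ell(N\lambda\rho)^{1-n/2}
J_{\ell+n/2-1}(N\lambda\rho)\,g(\theta).
\end{equation}
Thus $E^*E$ acts on $H_\ell$ as multiplication by a number $d_\ell>0$.

\begin{lemm}\label{l:singular}
1. For $\lambda$ in a bounded set, $d_\ell\leq e^{CN-\ell}$ for all
$\ell$.

2. Uniformly for $\lambda$ in a compact subset of $\mathbb C_+$ and
bounded $\ell/N$,
$$
N^{-1}\log d_\ell\leq p(\lambda,\ell/N)+o(1).
$$
For imaginary $\lambda$ this is an equality.
\end{lemm}
\begin{proof}
The power series gives
\begin{equation}\label{e:series}
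|z^{1-n/2}J_{\ell+n/2-1}(z)|\leq Ce^{|z|}|z|^\ell/\ell!,
\end{equation}
which implies part~1. Fix a small $\varepsilon>0$ and suppose that
$\ell\geq\varepsilon N$. By (\ref{e:series}), sufficiently small $\rho$
contribute negligibly to $d_\ell$. For the other $\rho\leq 1$, Debye's
asymptotics \cite[Chapter~10]{O} give
$$
N^{-1}\log|J_{\ell+n/2-1}(N\lambda\rho)|^2=p(\rho\lambda,\ell/N)+o(1),
$$
and the right-hand side is largest at $\rho=1$. For
$\ell\leq\varepsilon N$, use $\|E\|\leq Ce^{N\Imag\lambda}$ and
$p(\lambda,0)=2\Imag\lambda$. The lower bound for these $\ell$ holds
since the modified Bessel function $I_\alpha$ decreases in $\alpha$.
Now let $\varepsilon\to0$.
\end{proof}

The bump condition enters only through the following statement.

\begin{lemm}\label{l:remez}
Assume (\ref{e:bump}) and fix $\sigma,M,\varepsilon>0$. For large $N$,
each $u=E_N(i\sigma)g$ with $g\in\bigoplus_{\ell\leq MN}H_\ell$
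satisfies
$$
\int_BV|u|^2\,dx\geq e^{-\varepsilon N}\int_B|u|^2\,dx.
$$
\end{lemm}
\begin{proof}
We may assume $A\leq1/2$. Put
$Y(\rho)=\int_{\mathbb S^{n-1}}|u(\rho\theta)|^2\,d\theta$ and
normalize $Y(1)=1$. With $\alpha=\ell+n/2-1$, the logarithmic
derivative in $\rho$ of the radial factor in (\ref{e:bessel}) is
$\ell/\rho+N\sigma(I_{\alpha+1}/I_\alpha)(N\sigma\rho)$. Since
$t/(t+2\alpha+2)\leq I_{\alpha+1}(t)/I_\alpha(t)\leq1$, the function
$Y$ is increasing and $cN\leq Y'/Y\leq CN$ on $[1/2,1]$. Hence
$\int_B|u|^2\leq1$, and the integral of $|V||u|^2$ over $|x|\leq1-A$ is
$O(e^{-cAN})$.

Let $q$ be a nonzero spherical polynomial of degree at most $MN$ and
let $\beta>0$ be small. We claim that, for a constant $C$ independent
of $\beta$, the set
\begin{equation}\label{e:remez}
\big\{|q|^2>e^{-CN\beta^{1/(n-1)}}\max|q|^2\big\}
\end{equation}
has measure greater than $\beta$. Indeed, by averaging, a set of
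measure at most $\beta$ meets some great circle through a maximum point
of $|q|$ in length $O(\beta^{1/(n-1)})$. On that circle we apply the
Remez inequality \cite[\S5.1]{BE}: a trigonometric polynomial of degree
$L$ which is bounded by 1 outside a set of length $t\leq\pi/2$ is
bounded by $e^{4Lt}$ everywhere. The claim follows.

Take $0<\delta<A$. By (\ref{e:bump}) there is $\eta>0$, and a set of
$\rho\in[1-\delta,1]$ of positive length, for which
$\{\theta\mid V(\rho\theta)<\eta\}$ has measure at most $\beta/2$. For
these $\rho$ we use (\ref{e:remez}) with $q=u(\rho\,\cdot)$. This gives
$$
\int_{|x|>1-A}V|u|^2\,dx\geq c'e^{-CN(\delta+\beta^{1/(n-1)})},
$$
with $c'>0$ independent of $N$ and $g$. It remains to choose $\delta$
and $\beta$ so that $C(\delta+\beta^{1/(n-1)})<\min(\varepsilon,cA)$.
\end{proof}

We also need Weyl's law for rough potentials, in any dimension.

\begin{lemm}\label{l:weyl}
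Let $f\in C_c^\infty(\mathbb R)$, or let $f\in C_c(\mathbb R)$ vanish
on $[0,\infty)$. Then
$$
(2\pi h)^n\tr\big(f(P(h))-f(-h^2\Delta)\big)\to
\iint\big(f(|\xi|^2+V)-f(|\xi|^2)\big)\,dx\,d\xi.
$$
\end{lemm}
\begin{proof}
Let $f$ be smooth and write $P_V=-h^2\Delta+V$. Then
$$
\tr\big(f(P_{V_1})-f(P_{V_0})\big)
=\int_0^1\tr\big((V_1-V_0)f'(P_{V_0+t(V_1-V_0)})\big)\,dt.
$$
For smooth potentials, the lemma follows from this formula and the
semiclassical functional calculus \cite{DS}. For uniformly bounded
potentials, $|f'(P_V)(x,x)|\leq Ce^{-P_V}(x,x)\leq Ch^{-n}$. The above
trace is thus $O(h^{-n}\|V_1-V_0\|_{L^1})$, and we may approximate $V$
in $L^1$. The second case follows by uniform approximation of $f$, as
$P(h)$ has $O(h^{-n})$ negative eigenvalues.
\end{proof}

Finally, let $n=1$ and let $V$ be supported in $[0,L]$. For
$0<x\leq L$ and $\beta\in\mathbb C$, let $\phi$ solve
$(P(h)-\lambda^2)\phi=0$ with $\phi(x)=1$ and $h\phi'(x)=i\beta$. Put
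$$
F_x(\pm\lambda,\beta)=h\phi'(0)\pm i\lambda\phi(0),\qquad
\rho_{x,\beta}(\lambda)=\frac{F_x(-\lambda,\beta)}{F_x(\lambda,\beta)},
$$
$$
\Phi_x(\lambda)=\int_0^x\big|\Imag\sqrt{\lambda^2-V(y)}\big|\,dy.
$$
The function $\Phi_x$ is even and continuous on $\mathbb C$. The
Laplacian of $|\Imag\xi|$ is twice the length measure on $\mathbb R$.
Changing variables $\xi=\sqrt{\lambda^2-V(y)}$, we see that
$\Delta\Phi_x/2\pi$ is the Weyl measure taken over $K=[0,x]$.

\begin{lemm}\label{l:riccati}
Fix $\lambda\in\mathbb C_+\setminus i\mathbb R$ and
$\beta,\tilde\beta\in\{0,\lambda\}$. As $h\to0$, we have
$h\log|F_x(\lambda,\beta)|\to\Phi_x(\lambda)$, $\rho_{x,\beta}=O(1)$,
and
$$
\limsup h\log|\rho_{x,\beta}-\rho_{L,\tilde\beta}|\leq-2\Phi_x(\lambda).
$$
\end{lemm}
\begin{proof}
By complex conjugation we may assume $\Real\lambda>0$. Put
$M=h\phi'/\phi$. Integration by parts gives $\Imag M\geq0$. Moreover,
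$M(y)$ lies in the Weyl disc of the potential $t\mapsto V(y+ht)$ on
$[0,T]$ for each $T\leq(x-y)/h$. These discs are uniformly bounded for
a fixed small $T$. When $x-y<Th$, we can bound $M(y)$ directly from the
equation $hM'=V-\lambda^2-M^2$. So $M=O(1)$.

At a Lebesgue point $y<x$ of $V$, the rescaled potentials converge in
$L^1_{\textrm{loc}}$ to the constant $V(y)$. The Weyl discs of this
constant shrink, as $T\to\infty$, to the point
$i\sqrt{\lambda^2-V(y)}$. Hence $M(y)$ converges to this point. By
dominated convergence, $h\log|\phi(y)|\to\Phi_x-\Phi_y$. Since
$F_x(\pm\lambda,\beta)=\phi(0)(M(0)\pm i\lambda)$ and
$|M(0)+i\lambda|\geq\Real\lambda$, we get the first two statements.

Let $\tilde\phi,\tilde M$ correspond to $(L,\tilde\beta)$. Constancy of
the Wronskian gives
$$
\big(\tilde M(0)-M(0)\big)\phi(0)\tilde\phi(0)
=\big(\tilde M(x)-i\beta\big)\tilde\phi(x),
$$
which implies the last statement.
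\end{proof}

\section{Proofs of the theorems}

We begin with Theorem~\ref{l:main}. For $\lambda\in\mathbb C_+$ and
$w\in\mathbb C$, let $\delta(w,\lambda)$ be the distance from
$\lambda^2$ to the set $[0,\infty)+w[-\|V\|_\infty,\|V\|_\infty]$. This
set contains the numerical range of $-N^{-2}\Delta+wV$. Where
$\delta>0$, the operator
$$
T=wV-w^2V(-N^{-2}\Delta+wV-\lambda^2)^{-1}V
$$
on $L^2(B)$ is therefore holomorphic in $(w,\lambda)$, and
\begin{equation}\label{e:T}
\|T-wV\|\leq C|w|^2/\delta.
\end{equation}
Let $J$ be the operator $g(\theta)\mapsto g(-\theta)$ and let $E^t$ be
the transpose of $E$. Put
\begin{equation}\label{e:s}
s_N(w,\lambda)=\det\Big(I+\frac{N^n\lambda^{n-2}}{2i(2\pi)^{n-1}}\,E^tTEJ\Big).
\end{equation}
This is the scattering determinant of $-N^{-2}\Delta+wV$, see
\cite[\S3.7]{DZ}. If $s^h(\lambda)$ denotes the scattering determinant
of $P(h)$, then for $w>0$
\begin{equation}\label{e:scale}
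s_N(w,\lambda)=s^h(\lambda/\sqrt w),\qquad h=1/(N\sqrt w).
\end{equation}

\begin{lemm}\label{l:upper}
1. Let $\lambda\in\mathbb C_+$ and $\tau\geq0$ vary in compact sets. If
$|w|\leq Ce^{-N\tau}$ and $\delta(w,\lambda)\geq1/C$, then uniformly
$$
N^{-n}\log|s_N(w,\lambda)|\leq v_\tau(\lambda)+o(1).
$$
2. For $\lambda$ in a bounded subset of $\mathbb C_+$,
$$
h^n\log|s^h(\lambda)|\leq C\big(1+|\log|\Imag\lambda^2||\big)^n.
$$
\end{lemm}
\begin{proof}
The singular value inequalities of Weyl and Horn give
$$
\log|s_N|\leq\sum_\ell\dim H_\ell\,\log\big(1+CN^n\|T\|d_\ell\big).
$$
In part~1 we have $\|T\|\leq Ce^{-N\tau}$. By Lemma~\ref{l:singular},
the terms with $\ell\geq MN$ are negligible for large $M$. The other
terms are bounded by $N^n$ times a Riemann sum for $v_\tau$, plus
$o(N^n)$. For part~2, take $w=1$ and use $\delta\geq|\Imag\lambda^2|$
and $d_\ell\leq e^{CN-\ell}$.
\end{proof}

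\begin{lemm}\label{l:lower}
For fixed $\sigma,\tau>0$, we have
$N^{-n}\log|s_N(ie^{-N\tau},i\sigma)|\to v_\tau(i\sigma)$.
\end{lemm}
\begin{proof}
Only the lower bound needs proof. At $\lambda=i\sigma$ we have
$E^t=E^*$. Since $n$ is odd, the scalar factor in (\ref{e:s}) equals
$\pm\gamma$, where $\gamma=cN^n>0$. Let $\Pi$ be the orthogonal
projection onto $\bigoplus_{\ell\leq MN}H_\ell$, with a large $M$ to be
chosen. Take $0<\varepsilon<\tau$ and put
$$
X=\pm\gamma e^{-N\tau}\,\Pi E^*VE\Pi,\qquad
X_0=\gamma e^{-N(\tau+\varepsilon)}\,\Pi E^*E\Pi,
$$
where the sign in $X$ is the sign of $V$ near the unit sphere. By
Lemma~\ref{l:remez}, $X\geq X_0\geq0$ for large $N$. Together with
(\ref{e:T}), this shows that the operator in (\ref{e:s}) has the form
$S_0+Z$, where
$$
S_0=I+X^{1/2}(\pm i+Y)X^{1/2}J,\qquad
\|Y\|\leq Ce^{-N(\tau-\varepsilon)}\leq1/2.
$$
Here $Y$ acts on the range of $\Pi$, and $Z$ collects the terms
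containing $I-\Pi$. By Lemma~\ref{l:singular}, $\|X\|\leq e^{CN}$ and
the trace norm of $Z$ is at most $e^{(C-M/3)N}$, with $C$ independent
of $M$.

The operator $H=X^{1/2}JX^{1/2}$ is self-adjoint, so
$\|H(I\pm iH)^{-1}\|\leq1$. From the factorization
$$
I+(\pm i+Y)H=\big(I+YH(I\pm iH)^{-1}\big)(I\pm iH)
$$
we see that the inverse of the left-hand side has norm at most 2, and
that
$$
|\det S_0|=|\det(I+(\pm i+Y)H)|\geq
2^{-\operatorname{rank}\Pi}\det(I+H^2)^{1/2}.
$$
The first fact implies $\|S_0^{-1}\|\leq1+C\|X\|$. Hence for large $M$
we have $\det(S_0+Z)=(1+o(1))\det S_0$.

For finite rank operators $X_1,X_2\geq0$, the number $\det(I+X_1X_2)$
increases with each of them. Since $X_0$ commutes with $J$,
$$
\det(I+H^2)=\det(I+X\cdot JXJ)\geq\det(I+X_0^2).
$$
Choose $M$ so large that also $p(i\sigma,M)<0$. By
Lemma~\ref{l:singular},
$$
\tfrac12\log\det(I+X_0^2)\geq N^n\big(v_{\tau+\varepsilon}(i\sigma)-o(1)\big).
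$$
As $\operatorname{rank}\Pi=O(N^{n-1})$, letting $\varepsilon\to0$
finishes the proof.
\end{proof}

We now move both $\lambda$ and $w$ away from the imaginary axis.

\begin{lemm}\label{l:spread}
For each compact set $Z\subset\mathbb C_+\setminus i\mathbb R$,
$$
\int_Z\int_1^4\big|N^{-n}\log|s_N(w,\lambda)|-v_0(\lambda)\big|
\,dw\,d^2\lambda\to0\quad\text{as }N\to\infty.
$$
\end{lemm}
\begin{proof}
Fix $\nu>0$ and put $w_\nu(\lambda)=ie^{-N\psi(\lambda,\nu)}$. On each
relatively compact open subset of $\Omega_\nu$, the function $w_\nu$
tends to zero uniformly. Hence $s_N(w_\nu(\lambda),\lambda)$ is
holomorphic there for large $N$. Lemma~\ref{l:upper}, applied with
$\tau=p(\lambda,\nu)$, gives
$$
N^{-n}\log|s_N(w_\nu(\lambda),\lambda)|\leq q_\nu(\lambda)+o(1).
$$
Here, since $p$ decreases in its second argument,
$$
q_\nu(\lambda)=v_{p(\lambda,\nu)}(\lambda)
=\int_0^\nu\big(p(\lambda,t)-p(\lambda,\nu)\big)\,d\varkappa(t).
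$$
The limits of integration do not depend on $\lambda$, so $q_\nu$ is
harmonic. At a point $i\sigma\in\Omega_\nu$, Lemma~\ref{l:lower} shows
that the inequality is asymptotically an equality. Since $\Omega_\nu$
is connected, Lemma~\ref{l:harnack} yields
\begin{equation}\label{e:leaf}
N^{-n}\log|s_N(w_\nu(\lambda),\lambda)|\to q_\nu(\lambda)
\quad\text{in }L^1_{\textrm{loc}}(\Omega_\nu).
\end{equation}

On $Z$, $|\Imag\lambda^2|$ is bounded below. So there is a bounded
connected complex neighborhood $U$ of $[0,4]$ such that $\delta$ is
bounded below on $U\times Z$. By Lemma~\ref{l:upper} with $\tau=0$,
there exist $\varepsilon_N\to0$ for which
$$
u_N(w,\lambda)=N^{-n}\log|s_N(w,\lambda)|-v_0(\lambda)-\varepsilon_N\leq0
\quad\text{on }U\times Z.
$$
This function is subharmonic in $w$. By Lemma~\ref{l:harnack}, for all
$w_0$ in a fixed neighborhood of zero and all $\lambda\in Z$,
\begin{equation}\label{e:harnack}
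\int_1^4|u_N(w,\lambda)|\,dw\leq C|u_N(w_0,\lambda)|.
\end{equation}

Let $\eta>0$ be small. By Lemma~\ref{l:phase}, we can split $Z$ into
finitely many Borel sets $Z_j$ and find $\nu_j>0$ such that
$\eta/2\leq p(\cdot,\nu_j)\leq\eta$ on $Z_j$. For $\lambda\in Z_j$, use
(\ref{e:harnack}) with $w_0=w_{\nu_j}(\lambda)$. Then (\ref{e:leaf})
gives
$$
\limsup_{N\to\infty}\int_Z\int_1^4|u_N|\,dw\,d^2\lambda
\leq C\sum_j\int_{Z_j}(v_0-q_{\nu_j})\,d^2\lambda\leq C\eta.
$$
The constant does not depend on $\eta$, and the lemma follows.
\end{proof}

Take $N=2^j$ in (\ref{e:scale}) and recall that $v_0$ is homogeneous of
degree $n$. Lemma~\ref{l:spread} then shows, for each compact
$Z\subset\mathbb C_+\setminus i\mathbb R$, that the average of
$\|h^n\log|s^h|-v_0\|_{L^1(Z)}$ over $h\in[2^{-j-1},2^{-j}]$ tends to
zero as $j\to\infty$. Chebyshev's inequality and a diagonal argument in
$Z$ produce a set $\mathcal E$ of density zero at the origin, outside
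which
\begin{equation}\label{e:conv}
h^n\log|s^h|\to v_0\quad\text{in }
L^1_{\textrm{loc}}(\mathbb C_+\setminus i\mathbb R).
\end{equation}
Theorem~\ref{l:main} is now a consequence of the next lemma.

\begin{lemm}\label{l:reduce}
If (\ref{e:conv}) holds along a sequence $h\to0$, then
$\mu_h\to\mathcal W_V+\mathcal S$ along this sequence.
\end{lemm}
\begin{proof}
We use the following facts from \cite[Chapter~3]{DZ}. There are no
resonances on $\mathbb R\setminus0$. The function $s=s^h$ is
meromorphic on $\mathbb C$, with $s(\lambda)s(-\lambda)=1$, and $|s|=1$
on $\mathbb R$. Its order of vanishing at $\lambda\neq0$ is
$m(-\lambda)-m(\lambda)$. Finally, put $\zeta=s'/(2\pi is)$, an even
real function on $\mathbb R$, and let $k_j$ be the bound states. The
Birman--Krein formula states that, for $f\in C_c^\infty(\mathbb R)$ and
some $c_h\geq0$ independent of $f$,
$$
\tr\big(f(P(h))-f(-h^2\Delta)\big)
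=\int_0^\infty f(\lambda^2)\zeta(\lambda)\,d\lambda
+\sum_jf(-k_j^2)+c_hf(0).
$$

Put $G_h(\lambda)=h^n\log|s(-\lambda)|$ for $\Imag\lambda<0$, and
$G_h=0$ elsewhere. On $\mathbb R$ we have $\log|s|=0$ and
$\partial_{\Imag\lambda}\log|s|=-2\pi\zeta$. Green's formula therefore
gives
\begin{equation}\label{e:green}
\mu_h+2h^nc_h\delta_0=\frac1{2\pi}\Delta G_h+\Xi_h,
\end{equation}
where
$$
\Xi_h(\varphi)=h^n\Big(\int_{\mathbb R}\varphi\,\zeta\,d\lambda
+\sum_j\big(\varphi(ik_j)+\varphi(-ik_j)\big)+2c_h\varphi(0)\Big).
$$
For $\varphi\in C_c^\infty(\mathbb C)$, consider the function
$f(t)=\varphi(\sqrt t)+\varphi(-\sqrt t)$ on $\mathbb R$. It is
continuous, and smooth on $[0,\infty)$. It is thus a sum of two
functions of the kinds allowed in Lemma~\ref{l:weyl}. That lemma and
the Birman--Krein formula show that
$\Xi_h\to\Xi=\mathcal W_V-\mathcal W_0$ in distributions.

Fix a disc $D$ centered at the origin and a cutoff $\chi\in C_c^\infty$
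equal to 1 on $D$. The potentials $\Psi_h=\log|\cdot|*(\chi\Xi_h)$
converge in distributions to
$\Psi=\log|\cdot|*(\chi\Xi)\in L^1_{\textrm{loc}}$. By (\ref{e:green}),
$G_h+\Psi_h$ is subharmonic on $D$. It is therefore dominated by its
convolution with a fixed radial mollifier. These convolutions are
locally bounded above, because $(G_h)_+$ is bounded in
$L^1_{\textrm{loc}}$ by part~2 of Lemma~\ref{l:upper}.

Off the two axes, $G_h+\Psi_h\to G+\Psi$ in distributions by
(\ref{e:conv}). By compactness, the convergence holds in
$L^1_{\textrm{loc}}(D)$. Taking Laplacians and using
Lemma~\ref{l:phase}, we obtain
$$
\mu_h+2h^nc_h\delta_0\to
\mathcal W_0+\mathcal S+\Xi=\mathcal W_V+\mathcal S.
$$
The limit has no atom at the origin, so $h^nc_h\to0$.
\end{proof}

\smallskip

We turn to Theorem~\ref{l:line}. After a translation, the convex hull
of the support of $V$ is $[0,L]$. The functions $F_x(\lambda,0)$ and
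$F_L(\lambda,\lambda)$ are entire and locally bounded by $e^{C/h}$. It
is enough to show that each sequence $h\to0$ has a subsequence along
which $\mu_h\to\mathcal W_V$, so we pass to subsequences freely. By
Lemma~\ref{l:riccati} and compactness, for any given $x$ we may assume
that $h\log|F_x(\lambda,0)|$ converges, in
$L^1_{\textrm{loc}}(\mathbb C)$ and almost everywhere, to a subharmonic
function $U_x$. We have $U_x=\Phi_x$ on $\mathbb C_+$.

The main step is to show that the reflection coefficient is not
exponentially small.

\begin{lemm}\label{l:edge}
We have $h\log|\rho_{L,0}|\to0$ almost everywhere on $\mathbb C_+$.
\end{lemm}
\begin{proof}
The limit in question is $u(\lambda)=U_L(-\lambda)-U_L(\lambda)$, and
$u\leq0$ by Lemma~\ref{l:riccati}. The nonzero roots of
$F_L(\cdot,0)$ are the resonances of the problem on $(-\infty,L]$ with
the Neumann condition at $L$. Its roots in $\mathbb C_+$ are simple and
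lie at the points $ik$, with $k$ a bound state. By \cite{Si} or
\cite[Theorem~2]{DG}, any two of these $k$ are separated by an
antibound state. In the limit this gives $\Delta u\geq0$, so we may
regard $u$ as a subharmonic function on $\mathbb C_+$.

Suppose that $u\not\equiv0$. Then $u<0$ everywhere. Comparing $u$ with
a small multiple of $\log|(\lambda-i)/(\lambda+i)|$, we find $c>0$ such
that
$$
u(\lambda)\leq-c\Imag\lambda\quad\text{for }\lambda\in\mathbb C_+,\ |\lambda|<1.
$$
Choose $0<x\leq\min(L,c/4)$ so small that $a=\int_0^x\sqrt{V_+}\,dy$
satisfies $8a<\pi c$. The inequality
$|\Imag\sqrt{\lambda^2-V}|\leq|\Imag\lambda|+\sqrt{V_+}$ shows that
$\Phi_x\leq x\Imag\lambda+a$ on $\mathbb C_+$. By
Lemma~\ref{l:riccati}, $U_x(-\lambda)-\Phi_x(\lambda)\leq
\max(u,-2\Phi_x)$ almost everywhere on $\mathbb C_+$. Hence, on the
upper half of the unit disc,
$$
U_x(\lambda)+U_x(-\lambda)\leq(2\Phi_x+u)_+
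\leq\Big(2a-\frac c2\Imag\lambda\Big)_+.
$$
By upper semicontinuity, $U_x(0)\geq\Phi_x(0)=a$. The sub-mean value
inequality now gives
$$
a\leq U_x(0)\leq\frac1\pi\int_{|\lambda|<1}U_x\,d^2\lambda
\leq\frac{8a^2}{\pi c}.
$$
Thus $a=0$; that is, $V\leq0$ almost everywhere on $[0,x]$. Moreover,
the sub-mean value inequality is an equality, so $U_x$ is harmonic in
the unit disc. Then $\Delta\Phi_x$ has no mass on the segment $i(0,1)$.
Recalling that $\Delta\Phi_x/2\pi$ is the Weyl measure over $[0,x]$, we
conclude that $V=0$ almost everywhere on $[0,x]$. This is impossible,
since $0$ belongs to the support of $V$.
\end{proof}

The nonzero resonances of $P(h)$ on the whole line are the nonzero
roots of $W(\lambda)=F_L(\lambda,\lambda)$, with the same
multiplicities. The transfer matrix of $[0,L]$ has determinant one,
which gives
$$
\frac{W(-\lambda)}{W(\lambda)}
=\frac{F_L(-\lambda,\lambda)}{W(\lambda)}\cdot
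\frac{F_L(\lambda,-\lambda)}{W(\lambda)}+\frac{4\lambda^2}{W(\lambda)^2}.
$$
The first fraction on the right is $\rho_{L,\lambda}$. The second is
the same quantity for the potential $V(L-y)$. Since $\Phi_L>0$ on
$\mathbb C_+$, Lemmas~\ref{l:riccati} and~\ref{l:edge} show that for
almost every $\lambda\in\mathbb C_+$ both fractions have modulus
$e^{o(1/h)}$, while the last term is exponentially small. Therefore
$h\log|W|\to\Phi_L$ almost everywhere on $\mathbb C$. By compactness,
this convergence holds in $L^1_{\textrm{loc}}(\mathbb C)$. We take
Laplacians and note that $\mathcal W_V$ has no atom at the origin.
Theorem~\ref{l:line} follows.

\smallskip

Next we prove Theorem~\ref{l:simon}. Let $R_0(\lambda)$ be the
continuation of $(-h^2\Delta-\lambda^2)^{-1}$. For $k>0$, consider the
self-adjoint operators
$$
Q_\pm(k)=\sgn V+|V|^{1/2}R_0(\pm ik)|V|^{1/2}
$$
on $L^2(\{V\neq0\})$. The dimension of $\ker Q_-(k)$ is at most
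$m(-ik)$. For $k\in[a,b]$, the difference $R_0(-ik)-R_0(ik)$ acts on
$L^2(B)$ as $c_nh^{-n}k^{n-2}EJE^*$, where $E=E_{1/h}(ik)$ and $c_n$ is
real \cite[\S3.1]{DZ}. If $n=1$, it has rank two. If $n\geq3$, we apply
part~1 of Lemma~\ref{l:singular}. In both cases, $Q_-(k)-Q_+(k)$ is the
sum of a self-adjoint operator of rank $O(h^{1-n})$ and a self-adjoint
operator of norm at most $t=e^{-2/h}$.

The operators $\sgn V+t'+Y$, with $|t'|<1$ and $Y$ compact and
self-adjoint, form a convex set of Fredholm operators. For $Q$ in this
set, let $\ind Q$ be the spectral flow \cite{Ph} from $\sgn V$ to $Q$.
It is the net number of eigenvalues which become strictly positive, and
it does not depend on the path. It is nondecreasing in $Q$, and a
finite rank perturbation changes it by at most the rank. Therefore
$$
\ind(Q_+(k)-t)-Ch^{1-n}\leq\ind Q_-(k)\leq\ind(Q_+(k)+t)+Ch^{1-n}.
$$

The family $Q_+(k)\pm t$ decreases strictly in $k$ and tends to
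$\sgn V\pm t$ as $k\to\infty$. Its kernel is isomorphic to the
eigenspace of $-h^2\Delta+|V|/(\sgn V\pm t)$ at $-k^2$. So
$\ind(Q_+(k)\pm t)$ is the number of bound states greater than $k$ for
a potential differing from $V$ by $O(t)$. By the min-max principle, for
small $h$,
$$
\ind Q_-(k_1)-\ind Q_-(k_2)\geq q-Ch^{1-n}.
$$
The left-hand side is at most
$\sum_{k\in[k_1,k_2]}\dim\ker Q_-(k)$, which proves
Theorem~\ref{l:simon}.

\smallskip

It remains to deduce the Corollary. The statement about bound states
follows from Lemma~\ref{l:weyl}. After a dilation if $n=1$,
Theorem~\ref{l:simon} then gives the lower bound on the number of
antibound states. For the upper bound, the segment $-i[a,b]$ is compact
and has $\mathcal S$-measure zero. Theorems~\ref{l:main}
and~\ref{l:line} thus give
$\limsup\mu_h(-i[a,b])\leq\mathcal W_V(-i[a,b])$, and the right-hand
side is $(2\pi)^{-n}$ times the stated volume.

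\end{document}
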